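\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator*{\avg}{avg}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\h{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\sceq}{\mathrel{\mathop:}=}

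\begin{document}

\title{A converse to Selberg's Weyl law for Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For congruence groups, the number of Maass cusp forms with spectral parameter up to $T$ is given by two main terms and an error $O(T)$. We show that this formula is an upper bound for every nonuniform cofinite Fuchsian group, and that only arithmetic groups attain it. More precisely, it is attained if and only if the group has the same cusps as a congruence group containing it.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Gamma$ is a Fuchsian group for which $\Gamma\backslash\h$ has finite area $V$ and $h\ge1$ cusps, and $N(T)$ is the number of linearly independent Maass cusp forms for $\Gamma$ with eigenvalue at most $\frac14+T^2$. In this article we determine all $\Gamma$ which have as many Maass cusp forms as congruence groups do. They turn out to be arithmetic.

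Transfer operators characterize the Maass cusp forms for large classes of lattices \cite{Pohl}, but it remains a basic problem to decide for which lattices these forms are abundant. The trace formula counts them only together with the winding number $M(T)$ of the scattering determinant \cite{Selberg, Iwaniec}:
\begin{equation}\label{weyl}
 N(T)+M(T)=\frac{V}{4\pi}T^2-\frac h\pi\, T\log T+O(T).
\end{equation}
For the principal congruence groups $\Gamma(q)$, this determinant is built from Dirichlet $L$-functions \cite{Selberg, Huxley}. One finds $M(T)=\frac h\pi T\log T+O(T)$, and hence
\begin{equation}\label{law}
 N(T)=\frac{V}{4\pi}T^2-\frac{2h}\pi\, T\log T+O(T).
\end{equation}
We refer to \eqref{law} as \textit{Selberg's law}.

Phillips and Sarnak \cite{PS} discovered that cusp forms can be destroyed by deforming the lattice. This led Sarnak \cite{Sarnak} to conjecture that $N(T)\sim\frac V{4\pi}T^2$ is possible only for arithmetic $\Gamma$; see \cite{Mueller} for a survey. Under hypotheses on eigenvalue multiplicities, this asymptotic was shown to fail for the generic member of certain families \cite{Wolpert, Judge, Luo}. Hillairet and Judge \cite{HJ} proved unconditionally that the generic hyperbolic triangle with one cusp has no positive Neumann eigenvalue. Such deformation arguments give no information on a prescribed lattice. For the nonarithmetic Hecke triangle groups, for instance, the evidence has been numerical \cite{HejhalHecke}.

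Here we prove the conjectured implication, for every lattice, when the Weyl law is taken in the form \eqref{law}. By a \textit{congruence group} we mean a subgroup of $\SL_2(\R)$ which contains some $\Gamma(q)$ with finite index. We say that $\Gamma$ is \textit{of congruence type} if a conjugate of $\Gamma$ is contained in a congruence group with the same number of cusps. We measure the deviation from Selberg's law by the \textit{deficiency}
\[
 D(T)\sceq\frac1T\left(\frac{V}{4\pi}T^2-\frac{2h}\pi\, T\log T-N(T)\right).
\]

\begin{thmA}
If $\Gamma$ is of congruence type, then $D(T)$ is bounded as $T\to\infty$. For every other nonuniform cofinite Fuchsian group, $D(T)\to+\infty$.
\end{thmA}

Thus the right hand side of \eqref{law} is an upper bound for all lattices. If it is attained along a single sequence $T_n\to\infty$, then $\Gamma$ is arithmetic. For example, the Hecke triangle group with angle $\pi/q$, $3\le q<\infty$, obeys Selberg's law precisely for $q\in\{3,4,6\}$. Among arithmetic groups, already the coefficient of $T\log T$ detects the congruence type.

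\begin{thmB}
If $\Gamma$ is arithmetic but not of congruence type, then there is $\eta>0$ such that, for all large $T$,
\[
 N(T)\le \frac{V}{4\pi}T^2-\Big(\frac{2h}\pi+\eta\Big)T\log T.
\]
\end{thmB}

Theorem~A does not settle Sarnak's conjecture in full. That conjecture asserts $D(T)\ne o(T)$ for nonarithmetic $\Gamma$, whereas our argument gives no rate of divergence for these groups.

The proof rests on the discrete orbits of $\Gamma$ in $\R^2$. In Section~\ref{sec_prelims} we interpret $M(T)$ as a mean time delay, in the sense of \cite{Smith}. We show that a wave of frequency $T$ sent in from a cusp cannot return substantially earlier than it does for a congruence group. If $D(T)$ is bounded, then almost all of the wave must return at about this earliest time. In Section~\ref{sec_arith} we deduce from an exact balance of masses that the diffraction of a discrete orbit is then confined to countably many lines. Positivity forces the determinants of pairs of orbit points to have bounded clustering, and this implies arithmeticity. Theorem~B is proved in Section~\ref{sec_noncong}.

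Several tools are borrowed. The mean value formula for pairs of orbit points, and the fact that their pair correlation is Poissonian on average, are due to Burrin and Fairchild \cite{BF}, building on \cite{Veech}. The diffraction of the orbit for $\SL_2(\Z)$ was computed in \cite{BMP}. The passage from bounded clustering to arithmeticity adapts the arguments for trace sets in \cite{Schmutz, GL}. The bilinear estimate in Section~\ref{sec_noncong} is in the spirit of \cite{BK}. The modular group serves as a running example.

\section{Cuspidal vectors, scattering matrices, and delays}\label{sec_prelims}

We regard $\Gamma$ as a subgroup of $G\sceq\SL_2(\R)$ containing $-I$. We write $x\wedge y\sceq x_1y_2-x_2y_1$ for $x,y\in\R^2$, and $e(z)\sceq e^{2\pi iz}$. Functions are identified with the measures of which they are the densities. Implied constants may depend on $\Gamma$ and on fixed test functions.

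\subsection{Cuspidal vectors}
For each cusp $a\in\{1,\dots,h\}$ we pick $g_a\in G$ such that the stabilizer of the cusp is $\pm g_a\left(\begin{smallmatrix}1&\Z\\0&1\end{smallmatrix}\right)g_a^{-1}$. We set $\Lambda_a\sceq\Gamma g_ae_1\subseteq\R^2$ and let $\mu_a$ be the counting measure of this discrete set. The elements of $\bigcup_a\Lambda_a$ are called \textit{cuspidal vectors}. There is $c_*>0$ such that cuspidal vectors $w'\ne\pm w$ satisfy $|w\wedge w'|\ge c_*$. The stabilizer of a cuspidal vector $w$ in $\Gamma$ is generated by
\[
 P_w\colon x\mapsto x+(w\wedge x)w.
\]
For $w\in\Lambda_b$ and $c\ne0$ let $S_{ab}(c)$ be the number of $P_w$-orbits in $\{v\in\Lambda_a\mid w\wedge v=c\}$. It is independent of $w$ and even in $c$. We define a measure on $\R$ by
\[
 \nu_{ab}\sceq\sum_{c\ne0}\frac{S_{ab}(c)}{|c|}\,\delta_c.
\]
For a measure or function $u$ on $\R$ and $w\ne0$, let $u^w$ be its pull-back under $x\mapsto w\wedge x$. Thus $u^{e_1}=dx_1\otimes u$. For $w\in\Lambda_b$, the measure $\nu_{ab}^w$ is the average of $\mu_a$ along the direction $w$.

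We normalize the Haar measure by $dg=dv\,dr$, where $ge_1=v$ and $ge_2=rv+v^*$, with $v^*$ a fixed solution of $v\wedge v^*=1$. Then $\Gamma\backslash G$ has volume $1/\kappa$, where $\kappa\sceq2/(\pi V)$. Unfolding the sum over $w$ gives (cf.\ \cite{Veech, BF})
\begin{align}
 \int_{\Gamma\backslash G}\sum_{w\in\Lambda_b}F(g^{-1}w)\,dg&=\int F(w)\,dw,\label{first}\\
 \int_{\Gamma\backslash G}\sum_{w\in\Lambda_b}\ \sum_{v\in\Lambda_a,\ v\ne\pm w}F(g^{-1}w,g^{-1}v)\,dg&=\iint F(w,x)\,d\nu_{ab}^w(x)\,dw.\label{second}
\end{align}

\subsection{The scattering matrix}
We use the following classical facts \cite{Selberg, Hejhal, Iwaniec}. The scattering matrix $\Phi(s)$ has the entries $\mathfrak g(s)L_{ab}(s)$, where, for $\Rea s>1$,
\[
 \mathfrak g(s)\sceq\sqrt\pi\,\frac{\mathbf\Gamma(s-\frac12)}{\mathbf\Gamma(s)},\qquad
 L_{ab}(s)\sceq\sum_{c>0}\frac{S_{ab}(c)}{c^{2s}}=\int_0^\infty c^{1-2s}\,d\nu_{ab}(c).
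\]
It continues meromorphically. Its poles in $\Rea s\ge\frac12$ are simple, finite in number, and lie in $(\frac12,1]$. Each entry has residue $1/V$ at $s=1$. The matrix is bounded for $\frac12\le\Rea s\le2$, $|\Ima s|\ge1$, and is unitary for $\Rea s=\frac12$. With $\varphi\sceq\det\Phi$, the function $M$ in \eqref{weyl} is given by
\[
 M(T)=-\frac1{2\pi}\int_0^T\frac{\varphi'}{\varphi}\big(\tfrac12+it\big)\,dt,
\]
and $M'$ is bounded from below. The Wiener--Ikehara Theorem and unitarity yield
\begin{equation}\label{unitary}
 \nu_{ab}([0,X])\sim\kappa X\quad\text{and}\quad \sum_b\big|L_{ab}(\tfrac12+it)\big|^2=\frac{t\tanh\pi t}{\pi}.
\end{equation}

\begin{example}\label{ex_modular}
For $\SL_2(\Z)$, the cuspidal vectors are the primitive integer vectors, $S_{11}$ is Euler's function, $\kappa=6/\pi^2$, and $L_{11}(s)=\zeta(2s-1)/\zeta(2s)$. For $\pm\Gamma(q)$, Huxley \cite{Huxley} showed that
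\[
 \varphi(s)=\pm A^{1-2s}\Big(\frac{\mathbf\Gamma(1-s)}{\mathbf\Gamma(s)}\Big)^h\prod_\chi\frac{L(2-2s,\ol\chi)}{L(2s,\chi)}
\]
with $A>0$ and finitely many Dirichlet characters $\chi$. Stirling's formula and the bound $\arg L(1+2it,\chi)=O(\log t)$ show that $D$ is bounded for these groups.
\end{example}

\subsection{Mean square bounds}

\begin{lemma}\label{poisson}
For $k\in C_c^\infty(\R^2)$ we have
\[
 \lim_{|x|\to\infty}\int_{\Gamma\backslash G}\Big|\sum_{v\in\Lambda_a}k(x-g^{-1}v)-\kappa\int k\,\Big|^2dg=\|k\|_2^2.
\]
Moreover, for $X\ge1$,
\begin{equation}\label{L2}
 \int_{|x|\le X}\mu_a\big(B(x,1)\big)^2dx\ll X^2\quad\text{and}\quad\sum_{0\le j\le X}\nu_{ab}\big([j,j+1)\big)^2\ll X.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{first} it suffices to show that the second moment of the sum tends to $\|k\|_2^2+\kappa|\int k|^2$. The pairs $(v,v)$ contribute $\|k\|_2^2$, and the pairs $(v,-v)$ contribute nothing for large $|x|$. By \eqref{second} the other pairs contribute
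\[
 \int k(x-w)\int\ol{k(x-w-z)}\,d\nu_{aa}^w(z)\,dw.
\]
By \eqref{unitary}, the inner integral tends to $\kappa\int\ol k$ uniformly as $|w|\to\infty$ with $x-w$ bounded. This proves the first claim.

Now take $k\ge0$ with $k\ge1$ on $B(0,2)$. For $g$ near the identity, $\mu_a(B(gx,1))\le\sum_vk(x-g^{-1}v)$. Integration over $g$ and $x$ gives the first bound in \eqref{L2}. For the second, we use coordinates in which $e_1\in\Lambda_b$. Then $X\nu_{ab}([j,j+1))\le\mu_a([0,2X]\times[j,j+1))$ for $0\le j\le X$. We cut this rectangle into unit squares, apply the Cauchy--Schwarz inequality, and sum over $j$.
\end{proof}

\subsection{The delay}\label{sec_delay}
Let $T$ be large and $R\sceq T/\pi$. For $F\in L^2(\R)$ we set $F^\sharp(t)\sceq\int F(y)e^{-2ity}\,dy$, so that $\|F^\sharp\|^2=\pi\|F\|^2$. For $j\in\Z$ we write $\|F\|_{(j)}$ for the $L^2$-norm of $F$ on $\log R+[j,j+1]$.

\begin{lemma}\label{local}
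Suppose that $p\in C_c^\infty(\R)$ and its first five derivatives are bounded by $B$, and that $F_1^\sharp=pF^\sharp$. Then
\[
 \|F_1\|_{(i)}\ll B\sum_j(1+|i-j|)^{-5}\|F\|_{(j)}.
\]
\end{lemma}

\begin{proof}
Let $\check p$ be the convolution kernel of the multiplier $p$. For $|i-j|\ge3$, the part of the operator which maps the $j$-th interval to the $i$-th one is unchanged if $\check p(y)$ is replaced by $y^5\check p(y)\cdot y^{-5}\psi(y-i+j)$, where $\psi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. The Fourier transform of the first factor is $O(B)$. That of the second has $L^1$-norm $O(|i-j|^{-5})$.
\end{proof}

For a Schwartz function $k$ on $\R$ let $\wh k(\tau)\sceq\int k(y)e(-\tau y)\,dy$, and define $Y^k_{ab}\in L^2(\R)$ by
\[
 (Y_{ab}^k)^\sharp(t)\sceq\wh k(t/T)\,L_{ab}(\tfrac12+it).
\]
By \eqref{unitary},
\begin{equation}\label{plancherel}
 R^{-2}\sum_b\|Y^k_{ab}\|^2=\int\tau\tanh(\pi T\tau)\,|\wh k(\tau)|^2\,d\tau.
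\end{equation}
If $k\in C_c^\infty(\R)$, then a shift of the contour to $\Rea s=2$ gives
\begin{equation}\label{explicit}
 Y^k_{ab}(y)=\int_0^\infty R\,k\big(R(y-\log c)\big)\,d\nu_{ab}(c)-\sum_\beta r_{ab,\beta}\,e^{\beta y}\int k(z)e^{-\beta z/R}\,dz.
\end{equation}
Here $\beta=2s-1\in(0,1]$ corresponds to the poles $s$, the numbers $r_{ab,\beta}$ are independent of $k$ and $T$, and $r_{ab,1}=\kappa$. The first term is estimated as in Gallagher's lemma \cite{Gallagher}. For any measure $u$ on $(0,\infty)$ and $X>0$,
\begin{equation}\label{gallagher}
 \int_{\log X}^{1+\log X}\Big|\int R\,k\big(R(y-\log c)\big)\,du(c)\Big|^2dy\ll(R+X)\sum_{0\le j\le3X}|u|\big([j,j+1)\big)^2.
\end{equation}
Indeed, after expanding the square, only pairs $c,c'\le3X$ with $|c-c'|\ll X/R$ contribute, each with weight $O(R)$.

We now choose $\alpha_T\in C_c^\infty(T/2,T)$ with values in $[0,1]$, equal to $1$ on $[T/2+1,T-1]$, and with derivatives bounded uniformly in $T$. We define a matrix-valued Schwartz function $\Psi_T$ and the \textit{excess delay} $E(T)\geq 0$ by
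\[
 \Psi_T^\sharp(t)\sceq\alpha_T(t)\,\Phi(\tfrac12+it),\qquad E(T)\sceq\frac1T\int_{\log R}^\infty(y-\log R)\,|\Psi_T(y)|^2\,dy,
\]
where $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{prop}\label{delay}
Let $T_0$ be a sufficiently large constant and $T\ge T_0$.
\begin{enumerate}[{\rm (i)}]
\item For $j\le0$ we have $\|\Psi_T\|_{(j)}\ll T^{1/2}(1+|j|)^{-4}$.
\item We have $D(T)\ge\sum_j2^{-j}E(2^{-j}T)-O(1)$, where the sum is over all $j\ge0$ with $2^{-j}T\ge T_0$.
\item $D$ is bounded if and only if $E$ is bounded.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $k\in C_c^\infty(\R)$ with $|\wh k|\ge1$ on $[-1,1]$. The first term in \eqref{explicit} vanishes for $y<\log c_*-1$. Hence \eqref{L2}, \eqref{plancherel} and \eqref{gallagher} give $\|Y^k_{ab}\|_{(j)}\ll T\min(1,e^{\beta_0j})$ for all $j$, with some $\beta_0>0$. The entries of $\Psi_T$ arise from the $Y_{ab}^k$ by the multiplier
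\begin{equation}\label{multiplier}
 p(t)=\alpha_T(t)\,\mathfrak g(\tfrac12+it)\big/\wh k(t/T).
\end{equation}
Lemma~\ref{local} applies with $B\ll T^{-1/2}$ and proves (i).

Since $\Phi$ is unitary and $(y\Psi_T)^\sharp=\frac i2(\Psi_T^\sharp)'$, Plancherel's formula yields
\[
 \int|\Psi_T(y)|^2\,dy=\frac h\pi\int\alpha_T^2\,dt\quad\text{and}\quad\int y\,|\Psi_T(y)|^2\,dy=\int\alpha_T^2\,M'\,dt.
\]
Together with (i), this shows that
\[
 \int\alpha_T^2\,M'\,dt=\frac h{2\pi}\,T\log T+T\,E(T)+O(T).
\]
As $M'$ is bounded from below, the left hand side lies between $M(T-1)-M(T/2+1)-O(1)$ and $M(T)-M(T/2)+O(1)$. By \eqref{weyl},
\[
 T\,D(T)=M(T)-\frac h\pi\, T\log T+O(T).
\]
Summing the second inequality along $T\mapsto T/2$ gives (ii). Summing the first along $T\mapsto T/2+2$ shows that $D$ is bounded from above if $E$ is bounded. With (ii), this gives (iii).
\end{proof}

\begin{cor}\label{easy}
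If $\Gamma$ is of congruence type, then $D$ is bounded.
\end{cor}

\begin{proof}
Let $\Gamma_1\subseteq\Gamma_2$ be lattices. Each orbit of cuspidal vectors for $\Gamma_2$ is a disjoint union of dilates of such orbits for $\Gamma_1$, one for each cusp lying above the given one. Hence each entry of the scattering matrix of $\Gamma_2$ is a finite sum of entries for $\Gamma_1$, multiplied by factors $r^{-2s}r'^{\,2-2s}$ with $r,r'>0$. The entries of $\Psi_T$ for $\Gamma_2$ are therefore fixed linear combinations of fixed translates of those for $\Gamma_1$. So boundedness of $E$ passes from $\Gamma_1$ to $\Gamma_2$. If the numbers of cusps agree, each sum has a single term, and boundedness also passes from $\Gamma_2$ to $\Gamma_1$. Now apply Example~\ref{ex_modular} and Proposition~\ref{delay}(iii).
\end{proof}

\section{Bounded deficiency and arithmeticity}\label{sec_arith}

The main step towards Theorem~A is the following statement.

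\begin{thm}\label{arith}
If $D(T_n)$ is bounded from above for some sequence $T_n\to\infty$, then $\Gamma$ is arithmetic.
\end{thm}

It results from Propositions~\ref{cluster} and \ref{integral} below. Throughout this section we fix such a sequence $(T_n)$ and a free ultrafilter on the indices. The symbol $\lim$ refers to $T=T_n$, $R=T_n/\pi$ along this ultrafilter. We also fix a cusp $a$ and write $\mu\sceq\mu_a$ and $\nu_b\sceq\nu_{ab}$.

\subsection{Diffraction measures}
On $\R^2$ we use the Fourier transform $\wh k(\xi)\sceq\int k(x)e(-\xi\wedge x)\,dx$. We call a complex Radon measure $u$ on $\R^d$, $d\in\{1,2\}$, \textit{admissible} if
\[
 \int_{|x|\le X}|u|\big(B(x,1)\big)^2dx\ll X^d\quad\text{for $X\ge1$.}
\]
Bounded functions are admissible. By \eqref{L2}, so are $\mu$, $\nu_b$ and $\nu_b^w$. For admissible $u,u'$ there is a unique Radon measure $m(u,u')$ on $\R^d\times\R^d$, tempered in the second variable, such that
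\begin{equation}\label{defm}
 \lim\int\chi(x)\,(k*u)(Rx)\,\ol{(k'*u')(Rx)}\,dx=\int\chi(x)\,\wh k(\xi)\,\ol{\wh{k'}(\xi)}\,dm(u,u')(x,\xi)
\end{equation}
for all $\chi\in C_c(\R^d)$ and all Schwartz functions $k,k'$. Indeed, for $u=u'$ and $\chi\ge0$, the left hand side is a continuous, positive, translation invariant form in $(k,k')$, so the Bochner--Schwartz Theorem applies. The general case follows by polarization. These are semiclassical measures in the sense of \cite{Gerard}. We write $m(u)\sceq m(u,u)$ and record their standard properties. The \textit{spectrum} of a function is the support of its Fourier transform.

\begin{itemize}
\item[(M1)] $m$ is sesquilinear, $m(u)\ge0$, and $|m(u,u')|(B)^2\le m(u)(B)\,m(u')(B)$ for bounded Borel sets $B$. For $d=2$, it is equivariant under the diagonal action of $G$ on the pairs $(x,\xi)$.
\item[(M2)] $m(p*u,u')=\wh p(\xi)\,m(u,u')$ if $p$ is a Schwartz function or a compactly supported measure.
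\item[(M3)] If $u'$ has compact spectrum, then $m(u')$ is carried by the points with $\xi$ in this spectrum, and $\int\chi\,dm(u,u')=\lim R^{-d}\int\chi(x/R)\,\ol{u'(x)}\,du(x)$.
\item[(M4)] For $u,u'$ on $\R$ and $w\ne0$, the measure $m(u^w,u'^{\,w})$ is carried by $\ell_w\sceq\R^2\times\R w$, and
\[
 \int\chi(x)A(\xi)\,dm(u^w,u'^{\,w})=\int\chi_w(c)A(\theta w)\,dm(u,u')(c,\theta),
\]
where $\chi_w$ is the density of the image of $\chi(x)\,dx$ under $x\mapsto w\wedge x$.
\item[(M5)] If $f$ is a bounded function on $\R$ and $w\wedge w'\ne0$, then $m(f^w\ol{f^{w'}})$ is $|w\wedge w'|^{-1}$ times the image of $m(f)\otimes m(f)$ under $(c,\theta,c',\theta')\mapsto(x,\theta w-\theta'w')$, where $w\wedge x=c$ and $w'\wedge x=c'$.
\end{itemize}
For (M3) one takes $\wh k=\wh{k'}=1$ near the spectrum and commutes the convolution with the slowly varying factor $\chi(x/R)$. For (M4) and (M5) one uses product test functions in adapted coordinates. We set
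\[
 \sigma\sceq m(\mu-\kappa)\quad\text{and}\quad\rho_b\sceq m(\nu_b-\kappa).
\]
The measure $\sigma$ is $\Gamma$-invariant. Since $\nu_b$ is real and even, $\rho_b$ is even in each of its variables $c$ and $\theta$.

\subsection{The balance of masses}
Let $\lambda$ be the image of $\sum_bc\,1_{\{c>0\}}\rho_b$ under $(c,\theta)\mapsto\tau=c\theta$.

\begin{prop}\label{mass1}
We have $\lambda\le|\tau|\,d\tau$ on $\R$, with equality on $(-1,1)$.
\end{prop}

\begin{proof}
Let $k\in C_c^\infty(\R)$ and $k_c\sceq c^{-1}k(\cdot/c)$. For bounded $z$ we have $R\log\frac{Rc}{Rc-z}=z/c+O(1/R)$, locally uniformly in $c>0$. Hence \eqref{explicit} and \eqref{L2} show that
\[
 (Rc)^{-1}\,Y^k_{ab}(\log Rc)-\big(k_c*(\nu_b-\kappa)\big)(Rc)
\]
tends to $0$ in $L^2_{\mathrm{loc}}(0,\infty)$. The kernel $k_c$ depends continuously on $c$. We may therefore freeze it on the pieces of a fine partition of unity and apply \eqref{defm}. For $\chi\in C_c(0,\infty)$ this gives
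\begin{equation}\label{mellin}
 \lim R^{-2}\int\chi(e^y/R)\,|Y_{ab}^k(y)|^2\,dy=\int\chi(c)\,c\,|\wh k(c\theta)|^2\,d\rho_b(c,\theta).
\end{equation}
By \eqref{plancherel} and density, \eqref{mellin} holds for all Schwartz functions $k$. We sum over $b$, let $\chi$ increase to $1$, and compare with \eqref{plancherel}. This yields
\begin{equation}\label{ineq}
 \int|\wh k|^2\,d\lambda\le\int|\wh k(\tau)|^2\,|\tau|\,d\tau,
\end{equation}
which is the first claim.

Now let $\wh k\in C_c^\infty(2^{-j-1},2^{-j})$ with $j\ge0$ fixed, and put $T'\sceq2^{-j}T$. By Proposition~\ref{delay}(ii), $E(T')$ is bounded along our sequence. With Proposition~\ref{delay}(i) it follows that
\[
 T^{-1}\int_{|y-\log R|>C}|\Psi_{T'}(y)|^2\,dy\to0\quad\text{as $C\to\infty$,}
\]
uniformly in large $n$. The function $Y_{ab}^k$ arises from an entry of $\Psi_{T'}$ by the multiplier $\wh k(t/T)/\mathfrak g(\frac12+it)$. By Lemma~\ref{local} with $B\ll T^{1/2}$, the same uniform decay holds for $R^{-2}|Y^k_{ab}|^2$. So no mass is lost as $\chi$ increases to $1$, and \eqref{ineq} is an equality for these $k$. Since $\lambda$ is even, the second claim follows.
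\end{proof}

In particular, for all $c_1,\eps>0$ we have, with an absolute constant,
\begin{equation}\label{small}
 \rho_b\big(\{c_1\le|c|\le4c_1\}\times[-\eps,\eps]\big)\ll c_1\eps^2.
\end{equation}

\begin{example}
For $\SL_2(\Z)$, Ramanujan's expansion of Euler's function shows that $\rho_1=dc\otimes\sum\kappa^2J(q)^{-2}\delta_{p/q}$. Here $p/q$ runs over the nonzero reduced fractions with squarefree $q$, and $J(q)=q^2\prod_{l\mid q}(1-l^{-2})$, the product being over primes. The equality in Proposition~\ref{mass1} reduces to $\sum_{q\text{ squarefree}}1/J(q)=\zeta(2)$.
\end{example}

On $\R^2\times\R^2$ we use the $G$-invariant function $\tau\sceq\xi\wedge x$, and we set $\Omega\sceq\{0<|\tau|<1\}$. We show next that the directional averages of $\mu$ account for all of $\sigma$ on $\Omega$.

\begin{prop}\label{mass2}
\begin{enumerate}[{\rm (i)}]
\item $\sigma$ vanishes on $\{x\ne0,\ \tau=0\}$.
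\item On $\Omega$, the measure $\sigma$ is carried by the union of the sets $\ell_w$ with $w$ cuspidal.
\item For $w\in\Lambda_b$, the measure $m(\mu-\nu_b^w)$ vanishes on $\Omega\cap\ell_w$.
\end{enumerate}
\end{prop}

\begin{proof}
We first bound the total mass. Let $\ol\sigma\sceq\int_{\Gamma\backslash G}(g^{-1})_*\sigma\,dg$. We apply \eqref{defm} to $(g^{-1})_*(\mu-\kappa)$, with $k=k'\in C_c^\infty(\R^2)$ and $0\le\chi\in C_c(\R^2\smallsetminus\{0\})$. By admissibility, the integrals on the left are locally equicontinuous in $g$. Hence their convergence is locally uniform in $g$, and Lemma~\ref{poisson} gives
\[
 \int\chi\,|\wh k|^2\,d\ol\sigma\le\int\chi\,dx\int|\wh k|^2\,d\xi.
\]
By Fatou's Lemma this extends to Schwartz functions $k$. Thus $\ol\sigma\le dx\,d\xi$ on $\{x\ne0\}$. The set in (i) is $G$-invariant and Lebesgue null, so (i) follows.

We identify $\{\tau\ne0\}$ with $G\times\R^\times$ by $\xi=ge_1$, $x=\tau ge_2$. Then $dx\,d\xi=dg\,|\tau|\,d\tau$. For a $\Gamma$-invariant measure $\sigma'$, let $[\sigma']$ be the image under $\tau$ of its restriction to a fundamental domain for $\Gamma$ in $G\times\R^\times$. Unfolding gives $\ol\sigma=dg\otimes[\sigma]$. Therefore
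\begin{equation}\label{total}
 [\sigma]\le|\tau|\,d\tau.
\end{equation}

We now compute the mass on the lines. Let $w\in\Lambda_b$, and use coordinates in which $w=e_1$. On $\ell_w$ we write $c=x_2$ and $\xi=\theta w$, so that $\tau=c\theta$. The stabilizer of $\ell_w$ in $\Gamma$ is $\pm\langle P_w\rangle$. Choose $0\le\psi\in C_c(\R)$ with $\sum_{j\in\Z}\psi(\cdot+j)=1$. The translates of
\[
 \Pi(x)\sceq\psi(x_1/x_2)\,1_{\{x_2>0\}}
\]
under this stabilizer sum to $1$ on $\{x_2\ne0\}$. On each line $\{x_2=c\}$, $c>0$, both $\Pi\mu$ and $\Pi\nu_b^w$ have mass $S_{ab}(c)$. Hence
\[
 \int\Pi(x/R)\,\chi(x_2/R)\,\ol{f(x_2)}\,d(\mu-\nu_b^w)(x)=0
\]
for $\chi\in C_c(0,\infty)$ and every function $f$. We take $f=k*(\nu_b-\kappa)$ with $\wh k\in C_c^\infty(\R)$. By (M2) and (M3), the image of $\Pi\cdot m(\mu-\nu_b^w,\nu_b^w-\kappa)$ in the $(c,\theta)$-plane vanishes. By (M4), the image of $\Pi\cdot m(\nu_b^w-\kappa)$ is $c\,1_{\{c>0\}}\rho_b$.

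We expand $\sigma$ according to $\mu-\kappa=(\nu_b^w-\kappa)+(\mu-\nu_b^w)$ and sum over the $h$ orbits of lines. On $\R^\times$ this gives
\[
 [\sigma]=\lambda+\sum_b\lambda_b+[\sigma_0].
\]
Here $\sigma_0$ is the restriction of $\sigma$ to the complement of all the $\ell_w$, and $\lambda_b$ is the image under $\tau$ of $\Pi\,1_{\ell_w}\,m(\mu-\nu_b^w)$. All terms are positive. By \eqref{total} and Proposition~\ref{mass1}, $[\sigma_0]$ and the $\lambda_b$ vanish for $0<|\tau|<1$. Since $m(\mu-\nu^w_b)$ is invariant under $\pm\langle P_w\rangle$, this proves (ii) and (iii).
\end{proof}

\subsection{Bounded clustering}
We will test $\mu$ against bounded functions of $w\wedge x$. The next lemma provides them.

\begin{lemma}\label{test}
There exist a cusp $b$, an open interval $I\subseteq(c_0/2,2c_0)$ with $c_0>0$, a compact interval $K\subseteq(0,\infty)$ with $c\theta<1$ on $I\times K$, a probability density $\chi_0\in C_c(I)$, and a bounded function $f$ with spectrum in $K$, such that
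\[
 \int\chi_0\,dm(\nu_b-\kappa,f)\ne0.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{mass1}, the support of some $\rho_b$ contains a point $(c_0,\theta)$ with $c_0>0$ and $0<c_0\theta<1$. So we can choose $I$, $K$, $\chi_0$ and a Schwartz function $k$, with $\wh k\ge0$ supported in $K$, such that $\int\chi_0\,\wh k\,d\rho_b>0$. For large $A$ let $u_A$ be the restriction of $\nu_b$ to the union of those intervals $I_j=[j,j+1)$ which have mass exceeding $A$. The function
\[
 f\sceq k*(\nu_b-u_A)=k*(\nu_b-\kappa)-k*u_A
\]
is bounded. By (M1) and (M2) it suffices to show that $\int\chi_0\,dm(k*u_A)\to0$ as $A\to\infty$. This integral is $O(\Sigma_A)$, where $\Sigma_A\sceq\lim R^{-1}\sum_{j\in RI}u_A(I_j)^2$.

Fix $0\le p\in C_c^\infty(\R)$ with $p\ge1$ on $[-2,2]$. Put $L\sceq A/(2\kappa\int p)$, which we may assume to be at least $1$, and $p_L\sceq p(\cdot/L)$. If $u_A(I_j)\ne0$ for some $j$ with $|j-x|\le L$, then $(p_L*\nu_b)(x)\ge A=2\,p_L*\kappa$. Hence, for all $x$,
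\[
 \sum_{|j-x|\le L}u_A(I_j)^2\le4\,\big|\big(p_L*(\nu_b-\kappa)\big)(x)\big|^2.
\]
We integrate against $\chi(x/R)$, where $0\le\chi\in C_c(0,\infty)$ equals $1$ near $\ol I$. With \eqref{small} we obtain
\[
 L\,\Sigma_A\ll\int\chi(c)\,L^2\,|\wh p(L\theta)|^2\,d\rho_b\ll1.
\]
Thus $\Sigma_A\ll1/A$.
\end{proof}

\begin{prop}\label{cluster}
Let $b$ be as in Lemma~\ref{test} and $\mc C\sceq\{w\wedge w'\mid w,w'\in\Lambda_b\}$. Then the number of elements of $\mc C$ in an interval of length $1$ is bounded.
\end{prop}

The proof uses the familiar principle that differences of large frequencies of a positive measure are often large frequencies again.

\begin{proof}
\textbf{Preliminary step:} Let $\omega$ and $\zeta$ be the images of $1_I\,m(f)$ and $\chi_0\,m(\nu_b-\kappa,f)$ under $(c,\theta)\mapsto\theta$. Let $K_0$ be the countable set of atoms of $\omega$. Since $\zeta(K)\ne0$, we have $z\sceq|\zeta(B)|>0$ for a set $B$ of one of the two forms
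\[
 \text{(a)}\quad B=K\smallsetminus K_0,\qquad\qquad\text{(b)}\quad B=\{\theta_0\}.
\]

There are compactly supported measures $p_l$ of total variation at most $2$ with $\wh p_l\to1_B$ in $L^2(\omega)$. In case (b) we take $p_l=l^{-1}e(\theta_0y)1_{[0,l]}(y)\,dy$. In case (a), consider finitely many atoms $\theta_j$ and the set of all $y$ for which every $e(\theta_jy)$ is close to $1$. This set has positive lower density. Let $q$ be the normalized Lebesgue measure on its intersection with a long interval $[0,Y]$. Then each $\wh q(\theta_j)$ is close to $1$. By Wiener's Lemma, $\wh q\to0$ in $L^2(1_B\omega)$ as $Y\to\infty$. So we can take $p_l$ of the form $\delta_0-q$.

The functions $f_l\sceq p_l*f$ have spectrum in $K$ and are bounded by $A\sceq2\sup|f|$. By (M1) and (M2),
\begin{equation}\label{conv}
 m(f_l)\to1_B\,m(f)\quad\text{and}\quad m(\nu_b-\kappa,f_l)\to1_B\,m(\nu_b-\kappa,f)
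\end{equation}
in total variation on $I\times\R$. From now on, implied constants may depend on the data fixed so far, but on nothing else.

\textbf{Main step:} Let $\eps>0$ be small, and suppose that $0<c_1<\dots<c_n\le c_1+\eps$ belong to $\mc C$. Since $\mc C=-\mc C$, it suffices to bound $n$. We use coordinates in which $e_1\in\Lambda_b$. Then there are vectors $w_i=(d_i,c_i)\in\Lambda_b$, and they are pairwise linearly independent. Let
\[
 \chi(x)\sceq c_1\chi_0(-c_1x_1)\,\psi(x_2),
\]
where $\psi$ is a continuous probability density supported in $[-\eta,\eta]$. For each $w=(d,c)$ with $c\ne0$ we have
\begin{equation}\label{density}
 \chi_w\to\frac{c_1}{|c|}\,\chi_0\Big(\frac{c_1}{c}\ \cdot\Big)\quad\text{as $\eta\to0$,}
\end{equation}
uniformly and with convergence of the supports. Note that $1\le c_i/c_1\le1+\eps/c_*$. Suppose that $\eps$ is below a fixed threshold, and that $\eta$ is small in terms of the $w_i$. Then each $\chi_{w_i}$ is supported in $I$, and
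\begin{equation}\label{close}
 \Big|\int\chi_{w_i}1_B\,dm(\nu_b-\kappa,f)-\zeta(B)\Big|\le\frac z2.
\end{equation}

For a bounded continuous function $H$ on $\R^2$ let
\[
 \langle H\rangle\sceq\lim R^{-2}\int\chi(x/R)\,\ol{H(x)}\,d\mu(x).
\]
By (M1), (M3) and Proposition~\ref{mass2}(i) we have $\langle1\rangle=\kappa$. Put $F_i\sceq f_l^{w_i}$. Over $\supp\chi$, the measure $m(F_i)$ is carried by $\Omega\cap\ell_{w_i}$. Hence Proposition~\ref{mass2}(iii) and (M4) give
\[
 \langle F_i\rangle=\int\chi\,dm(\mu-\kappa,F_i)=\int\chi\,dm(\nu_b^{w_i}-\kappa,F_i)=\int\chi_{w_i}\,dm(\nu_b-\kappa,f_l).
\]
Since $\mu$ is positive, $|\langle\sum_iF_i\rangle|^2\le\kappa\,\langle|\sum_iF_i|^2\rangle$. We let $l\to\infty$ and use \eqref{conv} and \eqref{close}. This yields
\begin{equation}\label{CS}
 \frac{n^2z^2}4\le\kappa^2A^2n+\kappa\sum_{i\ne j}\limsup_{l\to\infty}\big|\langle F_i\ol{F_j}\rangle\big|.
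\end{equation}

Let $i\ne j$. The spectrum of $F_i\ol{F_j}$ lies in the compact set $Kw_i-Kw_j$, which does not contain $0$. Hence
\[
 \langle F_i\ol{F_j}\rangle=\int\chi\,dm(\mu-\kappa,F_i\ol{F_j}).
\]
By (M5), the measure $m(F_i\ol{F_j})$ is carried over $\supp\chi$ by points at which $\tau$ is a difference of two numbers in $(0,1)$. By (M1) and Proposition~\ref{mass2}, only the countably many sets $\Omega\cap\ell_w$ contribute to the integral.

In case (a), the pairs $(\theta,\theta')\in K^2$ with $\theta w_i-\theta'w_j\in\R w$ lie on a line. It is a null set for $1_B\omega\otimes1_B\omega$, because $1_B\omega$ has no atoms. By (M1), (M5) and \eqref{conv}, $\langle F_i\ol{F_j}\rangle\to0$ as $l\to\infty$.

In case (b), only the frequency $\xi_{ij}\sceq\theta_0(w_i-w_j)$ survives in the limit. Since $\int\chi\,dm(F_i\ol{F_j})\le A^4$, we obtain
\[
 \limsup_{l\to\infty}\big|\langle F_i\ol{F_j}\rangle\big|^2\le A^4\int_{\Omega\cap\{\xi=\xi_{ij}\}}\chi\,d\sigma.
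\]
The right hand side vanishes unless $\xi_{ij}=\theta w$ with $\theta>0$ and $w=(d,c)\in\Lambda_{b'}$ for some cusp $b'$. In that case $\theta c=\theta_0(c_i-c_j)\ne0$. Hence $|c|\ge c_*$, and so $\theta\ll\eps$. Only finitely many such $w$ occur, and they do not depend on $\eta$. We may thus assume that $\eta$ is so small that each $\chi_w$ is supported in $(c/c_1)I$. Moreover $\chi_w\le(c_1/|c|)\sup\chi_0$. Now Proposition~\ref{mass2}(iii), (M4) and \eqref{small} give
\[
 \int_{\Omega\cap\{\xi=\xi_{ij}\}}\chi\,d\sigma\le\int_{\R\times\{\theta\}}\chi_w\,d\rho_{b'}\ll\theta^2\ll\eps^2.
\]

In both cases \eqref{CS} becomes $z^2/4\le\kappa^2A^2/n+O(\eps)$. For a sufficiently small fixed $\eps$, this bounds $n$.
\end{proof}

\subsection{Integrality}

\begin{prop}\label{integral}
If the number of elements of $\mc C$ in an interval of length $1$ is bounded, then $\Gamma$ is arithmetic.
\end{prop}

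\begin{proof}
Let $\mc B\sceq\{c^2\mid c\in\mc C,\ c\ne0\}$, and let $\beta=c^2\in\mc B$ with $c=w\wedge w'$. For $k\in\Z$ we have
\[
 (P_w^kw')\wedge w'=k\beta\quad\text{and}\quad(P_{w'}w)\wedge(P_w^kw')=c(1+k\beta).
\]
Thus $\beta\Z\subseteq\mc C$, $\beta^2\in\mc B$, and $\beta(1+k\beta)^2\in\mc B$ for all $k\ge0$.

We first show that $\beta\in\Q$. Suppose that $\beta_1,\dots,\beta_n\in\mc B$ have pairwise irrational ratios. By Dirichlet's Approximation Theorem, there are arbitrarily large numbers within $\frac12$ of all the sets $\beta_i\Z$. The $n$ nearby multiples are nonzero and hence distinct. So $n$ is bounded, and $\mc B$ meets only finitely many cosets of $\Q^\times$. Consequently there are distinct $k_1,k_2,k_3\ge0$ such that the numbers $y_i\sceq(1+k_i\beta)/(1+k_1\beta)$ have rational squares. We have $y_3=ty_2+1-t$ with $t=(k_3-k_1)/(k_2-k_1)\notin\{0,1\}$. Squaring shows that $y_2\in\Q$, and hence $\beta\in\Q$.

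Suppose now that $\beta=r/s$ in lowest terms with $s>1$. Given $n$, choose powers of two $m_1<\dots<m_n$ with $\beta^{m_i}s^{m_i-m_{i+1}}<1/n$ for $i<n$. Choose also disjoint intervals $J_1,\dots,J_{n-1}\subseteq(0,1)$ of length $1/n$. We construct $x\in\beta^{m_n}\Z$ with
\[
 x\in\beta^{m_i}\Z+J_i\quad\text{for all $i<n$,}
\]
by descending induction on $i$. The number $s^{m_n-m_{i+1}}\beta^{m_n}$ lies in $\beta^{m_j}\Z$ for all $j>i$. Modulo $\beta^{m_i}\Z$ it generates $\beta^{m_i}s^{m_i-m_{i+1}}\Z$. Adding a suitable multiple of it to $x$ therefore achieves the $i$-th condition and preserves those for $j>i$. Since $\beta^{m_i}\Z\subseteq\mc C$, the interval $(x-1,x)$ contains $n-1$ elements of $\mc C$. For large $n$ this is a contradiction. Hence $\mc B\subseteq\Z$.

The matrices $X_w\sceq P_w-I$, $w\in\Lambda_b$, span $\mathfrak{sl}_2(\R)$ and satisfy $\tr(X_wX_{w'})=-(w\wedge w')^2\in\Z$. They therefore generate a lattice in $\mathfrak{sl}_2(\R)$, which is preserved by conjugation with any $\gamma\in\Gamma$. The trace of this conjugation is $(\tr\gamma)^2-1$. So $(\tr\gamma)^2\in\Z$ for all $\gamma\in\Gamma$. By Takeuchi's criterion \cite{Takeuchi}, a cofinite Fuchsian group with this property is arithmetic.
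\end{proof}

\section{The effect of noncongruence cusps}\label{sec_noncong}

Let $\Gamma$ now be arithmetic. After a conjugation it is commensurable with $\SL_2(\Z)$, and its elements are scalar multiples of rational matrices. We set $\Gamma_1\sceq\Gamma\cap\SL_2(\Z)$ and $\Gamma_q\sceq\Gamma_1\cap\Gamma(q)$, and we let $\mc P$ be the set of primitive vectors in $\Z^2$. A disc of radius $W\ge1$ about $0$ contains $O(W^2)$ points of $g\mc P$, uniformly in $g\in G$.

The positive Laplace spectrum of $\Gamma_q\backslash\h$ is bounded away from $0$ uniformly in $q$; see \cite{KS}, or \cite{BV} for the corresponding expansion property. By the standard bounds for matrix coefficients \cite{CHH}, there is therefore $\eta_0>0$ such that, uniformly in $q$ and $Z\ge1$,
\begin{equation}\label{mixing}
 \avg_{\Gamma_q\backslash G}H_1(g)\,H_2\big(g\left(\begin{smallmatrix}1/Z&0\\0&Z\end{smallmatrix}\right)\big)\ll Z^{-\eta_0}\,\|H_1\|_{C^1}\|H_2\|_{C^1}
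\end{equation}
whenever $H_2$ has average $0$. Here $\avg$ denotes the integral against the invariant probability measure.

Suppose that a function $u$ on $\R^2\smallsetminus\{0\}$ is invariant under a lattice $\Gamma'$ commensurable with $\Gamma$ and is supported on finitely many discrete $\Gamma'$-orbits. As in \eqref{first}, there is a number $\mean(u)$ such that
\[
 \avg_{\Gamma'\backslash G}\sum_vu(v)F(g^{-1}v)=\mean(u)\int F.
\]
It does not depend on $\Gamma'$ and is unchanged if $u$ is composed with an element of $\Gamma$. The indicator function of $r\Lambda_a$ has mean $\kappa/r^2$.

Suppose further that $u$ is supported on $\mc P$, and fix $w_0\in\mc P$. For $c\ge1$ let $u_0(c)$ be the average of $u$ over the integer points of the line $\{w_0\wedge v=c\}$. For $F$ supported in $\{w\wedge x>0\}$, the unfolding \eqref{second} takes the form
\begin{equation}\label{third}
 \avg_{\Gamma'\backslash G}\sum_{w\in\Gamma'w_0}\sum_vu(v)F(g^{-1}w,g^{-1}v)=\mean(1_{\Gamma'w_0})\sum_{c\ge1}u_0(c)F_*(c),
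\end{equation}
where $F_*$ is the density of the image of $F(w,x)\,dw\,dx$ under $(w,x)\mapsto w\wedge x$.

\begin{prop}\label{saving}
Let $u\colon\mc P\to\R$ be $\Gamma_1$-invariant, and suppose that its restriction to each coset of each $q\Z^2$ has mean $0$. Then there is $\eta>0$ such that
\[
 \sum_{1\le c\le X}u_0(c)^2\ll X^{1-\eta}.
\]
\end{prop}

\begin{proof}
The functions $u$ and $u_0$ are bounded. We first show, by the usual thickening argument \cite{EM}, that
\begin{equation}\label{AP}
 \sum_{c\le Z,\ c\equiv c_0\bmod q}u_0(c)\ll q^3Z^{1-\eta_1}
\end{equation}
for some $\eta_1>0$. It suffices to treat a range $Z<c\le Z'$ with $Z$ large and $Z'\le2Z$. We apply \eqref{third} to $\Gamma_q$, to the restriction of $u$ to $\{w_0\wedge v\equiv c_0\bmod q\}$, and to
\[
 F(w,x)=\psi_1(w_1)\,\psi(w_2)\,\psi(Zx_1)\,\psi_2(x_2/Z).
\]
Here $\psi$ and $\psi_1$ are smooth probability densities supported in $[-1,1]$ and $[1,1+\eps]$, respectively, and $\psi_2$ is the indicator function of $[1,Z'/Z]$ smoothed at scale $\eps$. Then $Z$ times the sum on the right of \eqref{third} differs from the desired sum by $O(\eps Z+1)$. The mean of $1_{\Gamma_qw_0}$ is $\gg q^{-3}$. The left hand side of \eqref{third} has the form \eqref{mixing} with $C^1$-norms $O(\eps^{-2})$, and $H_2$ has average $0$ by hypothesis. So the desired sum is $O(\eps Z+1+q^3\eps^{-4}Z^{1-\eta_0})$. Taking $\eps$ to be a small negative power of $Z$ proves \eqref{AP}.

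Next, fix nonnegative bump functions $A$ and $B$ supported near $e_1$ and $e_2$, such that $H\sceq(A\otimes B)_*$ is supported in $[\frac12,2]$ and is positive at $1$. For $1\le W\le X$, formula \eqref{third} gives
\[
 X\sum_cH\Big(\frac cX\Big)u_0(c)^2\ll\Big|\avg_{\Gamma_1\backslash G}\sum_vu(v)\,B\Big(\frac{g^{-1}v}{X/W}\Big)\sum_{w\in\Gamma_1w_0}A\Big(\frac{g^{-1}w}W\Big)u_0(w\wedge v)\Big|.
\]
We apply the Cauchy--Schwarz inequality in $(g,v)$ and extend the sum to all $v\in\Z^2$. By Siegel's mean value formula, the square of the right hand side is
\[
 \ll\frac{X^2}{W^2}\avg_{\Gamma_1\backslash G}\sum_{w,w'}A\Big(\frac{g^{-1}w}W\Big)A\Big(\frac{g^{-1}w'}W\Big)\sum_{v\in\Z^2}B\Big(\frac{g^{-1}v}{X/W}\Big)u_0(w\wedge v)\,u_0(w'\wedge v).
\]
For each $g$, there are $O(W^2)$ relevant vectors $w$. So the terms with $w=w'$ contribute $O(X^2)$ to the average.

For $w\ne w'$ put $q\sceq|w\wedge w'|$, so that $1\le q\ll W^2$. The pairs $(c,c')=(w\wedge v,w'\wedge v)$ form a lattice containing $q\Z^2$. For each of the $O(X)$ relevant values of $c'$, the variable $c$ runs over at most $q$ residue classes modulo $q$. The weight is the restriction of $B$ to a line and thus has bounded variation in $c$. By \eqref{AP} and partial summation, the sum over $v$ is $O(W^8X^{2-\eta_1})$. Altogether,
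\[
 \Big(\sum_cH\Big(\frac cX\Big)u_0(c)^2\Big)^2\ll W^{-2}\big(X^2+W^{12}X^{2-\eta_1}\big).
\]
We take $W=X^{\eta_1/12}$ and sum over a geometric progression of values of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The group $\Delta_q\sceq\bigcap_{\gamma\in\Gamma}\gamma\Gamma(q)\gamma^{-1}$ is a finite intersection of rational conjugates of $\Gamma(q)$. Hence it is a congruence group, and it is normalized by $\Gamma$. The congruence groups $\Gamma\Delta_q$ contain $\Gamma$ with finite index. Choose $q_0$ such that this index is minimal. Then $\ol\Gamma\sceq\Gamma\Delta_{q_0}$ equals $\Gamma\Delta_q$ for every multiple $q$ of $q_0$.

Since $\Gamma$ is not of congruence type, two distinct cusps $a,a'$ of $\Gamma$ are equivalent under $\ol\Gamma$. So $\Lambda_a$ and $r\Lambda_{a'}$ lie in a single $\ol\Gamma$-orbit $\mc O$, for some $r>0$. The function
\[
 u\sceq1_{\Lambda_a}-r^2\,1_{r\Lambda_{a'}}
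\]
is $\Gamma$-invariant and has mean $0$. For $q_0\mid q$, the group $\Gamma$ permutes the finitely many $\Delta_q$-orbits in $\mc O$ transitively. Hence the restrictions of $u$ to these orbits have equal means, and so these means are $0$. The set $\mc O$ is contained in finitely many disjoint dilates of $\mc P$. Since $\Delta_q\subseteq\Gamma(q)$, the restriction of $u$ to each of them satisfies, after rescaling, the hypotheses of Proposition~\ref{saving}.

The average of $u$ along a vector in $\Lambda_b$ is given by the measure $\nu_b^*\sceq\nu_{ab}-r\,\nu'_{a'b}$, where $\nu'_{a'b}$ is the image of $\nu_{a'b}$ under $c\mapsto rc$. By Proposition~\ref{saving} there is $\eta\in(0,1)$ with
\[
 \sum_{0\le j\le X}|\nu_b^*|\big([j,j+1)\big)^2\ll X^{1-\eta}\quad\text{for all $b$ and all $X\ge1$.}
\]
Let $k$ be as in the proof of Proposition~\ref{delay}, and set
\begin{align*}
 Y_b^*(y)&\sceq Y^k_{ab}(y)-r\,Y^k_{a'b}(y-\log r),\\
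 \Psi_b^*(y)&\sceq\Psi_T(y)_{ab}-r\,\Psi_T(y-\log r)_{a'b}.
\end{align*}
Formula \eqref{explicit} expresses $Y_b^*$ in terms of $\nu_b^*$, and the terms with $\beta=1$ cancel. After decreasing $\eta$, all other exponents satisfy $2\beta\le2-\eta$. By \eqref{gallagher}, the integral of $|Y_b^*|^2$ over $y\le(1+\eta/4)\log R$ is $O(R^{2-\eta/2})$. Its integral over $\R$ is $O(R^2)$. Lemma~\ref{local} for the multiplier \eqref{multiplier} now shows that the integral of $|\Psi^*_b|^2$ over $y\le(1+\eta/5)\log R$ is $o(T)$.

On the other hand, the rows $a$ and $a'$ of $\Phi(\frac12+it)$ are orthonormal, so that
\[
 \sum_b\|\Psi_b^*\|^2=\frac{1+r^2}\pi\int\alpha_T^2\,dt\gg T.
\]
Hence the integral of $|\Psi_T|^2$ over $y\ge(1+\eta/5)\log R-|\log r|$ is $\gg T$. It follows that $E(T)\gg\log T$. By Proposition~\ref{delay}(ii), $D(T)\gg\log T$ for all large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
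The first assertion is Corollary~\ref{easy}. If $D(T)$ does not tend to $+\infty$, then $\Gamma$ is arithmetic by Theorem~\ref{arith}. By Theorem~B it is then of congruence type.
\end{proof}

\end{document}
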